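\documentclass[10pt]{amsart}
\usepackage[a4paper,top=3cm,bottom=4cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^{n}}
\renewcommand{\H}{\mathcal H}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\pa}{\partial}
\newcommand{\Per}{\mathrm{Per}_r^\phi}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\osc}{\operatorname*{osc}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Convex sets under nonlocal curvature flows]{Convex sets under nonlocal curvature flows:\\ degenerate and round extinction}
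\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how thin convex bodies disappear under the fractional mean curvature flow and under the Minkowski flow. For the fractional flow we prove that the theorems of Gage--Hamilton and Huisken are false, in every dimension $N\ge2$ and for every order $s\in(0,1)$. For every sufficiently flat symmetric convex body, the ratio of diameter to inradius diverges at a polynomial rate, and the blow-up at the extinction time is a slab. The Minkowski flow behaves in the opposite way. For arbitrary, possibly crystalline, anisotropy and mobility, a convex body containing no Wulff shape of the interaction radius shrinks to a point. Under a subspace concentration condition, all its rescaled limits solve a logarithmic Minkowski problem. In the isotropic case the body becomes round, however flat it is initially.
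\end{abstract}

\maketitle

\section{Introduction}

A convex body moving by mean curvature shrinks to a point in finite time, and becomes round as it does so. This was proved by Gage and Hamilton \cite{GH} in the plane and by Huisken \cite{Hui} in higher dimensions. We ask what remains of this theorem when the curvature is nonlocal.

There are two standard nonlocal motions. The first is the fractional mean curvature flow of order $s\in(0,1)$,
\begin{equation}\label{frac}
V=-H_s,\qquad H_s(X,E):=\mathrm{p.v.}\int_{\R^N}\frac{\chi_{E^c}(Y)-\chi_E(Y)}{|X-Y|^{N+s}}\,dY,
\end{equation}
where $V$ is the outer normal velocity. Its level set formulation is well posed \cite{Imb,CMP15}, and smooth solutions exist for short times \cite{JL}. The second is the Minkowski flow. Let $\phi,\psi$ be norms, let $W$ be the Wulff shape of $\phi$, and set $W_r(c):=c+rW$. The Minkowski flow is the motion
\begin{equation}\label{mink}
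V=-\psi(\nu)\mathcal K_r^\phi,
\end{equation}
where $\mathcal K_r^\phi$ is the first variation of
\begin{equation}\label{per}
\Per(E):=\frac1{2r}\int_{\R^N}\osc_{W_r(c)}\chi_E\,dc .
\end{equation}
A regularised version was studied in \cite{CMP12}. Cagnetti, Morini and Reggiani \cite{CMR} gave a distributional theory covering both \eqref{frac} and the isotropic case of \eqref{mink}. Our starting point is the work of Anastasi, Cagnetti and Morini \cite{ACM}. They construct \eqref{mink} by minimising movements for every anisotropy, under a compatibility condition on $\psi$, and identify its limit as $r\to0$.

Much less is known about the shape of the solutions near extinction. The flow \eqref{frac} preserves convexity \cite{CNR}. It can pinch a neck even in the plane \cite{CSV18}, and it has self-shrinkers bounded by several concentric spheres \cite{CN}. Its volume-preserving version drives convex sets to a ball, under a regularity assumption \cite{CSV20}. For \eqref{mink}, neckpinches, convexity and travelling waves in the plane are discussed in \cite{DNV}. To our knowledge, it was not known for any $s$ and $N$ whether \eqref{frac} makes all convex bodies round, and no roundness theorem was available for \eqref{mink} in dimension $N\ge3$.

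Under both flows a thin slab collapses in finite time, whereas it is stationary for the mean curvature flow. Thin convex bodies are therefore the natural test, and we find that the two flows treat them in opposite ways.

First, we show that \emph{the Gage--Hamilton and Huisken theorems fail for \eqref{frac}, for every $N\ge2$ and every $s\in(0,1)$}. Fix $0<\kappa<(1-s)/2$. By Theorem~\ref{thm:frac}, the evolution $E(t)$ of every sufficiently flat symmetric convex body, for instance a flat ellipsoid, satisfies
\[
\frac{\diam E(t)}{\operatorname{inradius}E(t)}\ge c\,(T-t)^{-\frac{\kappa}{1+s}}
\]
up to its extinction time $T$. Rescaled to unit thickness, it converges to a slab. The effect is a nonlocal one: the local planar flow with the same scaling, by the $s$-th power of the curvature, makes all convex curves round when $s>1/3$ \cite{And03}.

Second, we consider \eqref{mink} for convex bodies containing no translate of $rW$, with arbitrary $\phi$ and $\psi$. By Theorem~\ref{thm:mink}, they always shrink to a point. If the measure $\psi S_W$ satisfies the strict subspace concentration condition of \cite{BLYZ}, then every limit $L$ of the bodies rescaled to unit volume solves the logarithmic Minkowski problem
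\[
\sigma_L\,S_L=\mathrm{const}\cdot\psi\,S_W .
\]
Here $\sigma_L$ is the support function and $S_L$ the surface area measure. \emph{In the isotropic case the limit is a ball, in every dimension.} In that case the law is formally $V=-\frac1{2r}\prod_i(1+r\kappa_i)$, where the $\kappa_i$ are the principal curvatures. In $\R^3$ this is Bloore's model \cite{Blo} for a pebble worn by spheres of radius $r$.

\medskip

We now outline the proofs. Section~\ref{sec:frac} treats the fractional flow. The half-thickness $a$ of a slab solves $\dot a=-c_0a^{-s}$. The linearisation at this solution preserves order, commutes with horizontal derivatives, and amplifies constants by the factor $a^{-s}$. Hence the curvature of the faces should grow at most like $a^{-s}$, and its scale-invariant size should decay like $a^{1-s}$. The exponent vanishes at $s=1$, in line with the neutral quadratic mode of cylindrical singularities of the mean curvature flow \cite{AV}.

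There are two obstacles to a proof. The distant parts of the body change the speed of the faces by much more than the curvature we wish to control, so comparison with barriers is not precise enough. Moreover, the solution is only a viscosity solution. We test the equation with the Laplacian of a positive solution of the adjoint linear problem. This removes the distant contribution, and by convexity it requires no regularity theory. The outcome is an improvement of flatness in the spirit of De Giorgi, Proposition~\ref{prop:flat}, which can be iterated down to the extinction time.

In Section~\ref{sec:mink} we show that the minimising movements of \cite{ACM} keep thin convex bodies convex. We use an entropic regularisation and Pr\'ekopa's theorem, a combination that we borrow from \cite{FGP}. We then identify the velocity of the limit flow, in the manner of \cite{LS}.

Section~\ref{sec:asym} contains the asymptotic analysis. On small bodies the Gauss curvature dominates in \eqref{mink}. This allows us to use the entropy of Firey \cite{Fir} in the form developed by Guan and Ni \cite{GN}. As in \cite{CH}, the entropy is monotone only up to an error, which has to be shown to be integrable. The last step in the isotropic case is the classification of shrinkers for the Gauss curvature flow \cite{And99,BCD}. A relation between crystalline motion and the logarithmic Minkowski problem in the plane goes back to Stancu \cite{Sta}.

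We do not decide which convex bodies, besides balls, become round under \eqref{frac}. For \eqref{mink} we make no claim about bodies that contain a translate of $rW$, to which our convexity argument does not apply.

\section{Preliminaries}\label{sec:prel}

We fix $N\ge2$, set $n:=N-1$, and write $\Sn$ for the unit sphere of $\R^N$. A convex body is a compact convex set with nonempty interior. Its support function is $\sigma_K(\nu):=\max_{x\in K}x\cdot\nu$. Its surface area measure $S_K$ is the image of $\H^n$ on $\pa K$ under the outer normal $\nu_K$. We use the following facts from \cite{Sch}. The measure $S_K$ depends weakly continuously on $K$, and
\[
\int\sigma_K\,dS_K=N|K|,\qquad S_{K+L}\ge S_L .
\]
For a norm $\psi$, the integral $\int\psi\,dS_K$ is monotone under inclusion.

If $0\in\Int K$, we denote by $\rho_K$ the radial function of $K$. For a.e.\ $\omega\in\Sn$ the normal $\nu$ at $\rho_K(\omega)\omega$ is unique, and the area element is $\rho_K^n(\omega\cdot\nu)^{-1}d\omega$. Given $f\in C(\Sn)$, let $K_\tau:=\{x:\ x\cdot\nu\le\sigma_K(\nu)+\tau f(\nu)\text{ for all }\nu\in\Sn\}$. For continuous $g$ we have Alexandrov's formula
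\begin{equation}\label{alex}
\frac d{d\tau}\Big|_{\tau=0}\int_{K_\tau}g\,dx=\int_{\pa K}g\,f(\nu_K)\,d\H^n .
\end{equation}
Indeed, $1/\rho_{K_\tau}(\omega)=\max_\nu\omega\cdot\nu/(\sigma_K(\nu)+\tau f(\nu))$. This is uniformly Lipschitz in small $\tau$, and gives $\pa_\tau\rho_{K_\tau}=f(\nu)/(\omega\cdot\nu)$ at $\tau=0$ wherever the normal is unique.

The symbol $B_\rho(y)$ denotes an open ball in $\R^n$, and $B_\rho:=B_\rho(0)$. For a function $v$ on $\R^n$ we put
\[
\de_zv(x):=2v(x)-v(x+z)-v(x-z),\qquad I[v](x):=\int_{|z|\le1}\frac{\de_zv(x)}{|z|^{n+1+s}}\,dz .
\]
Suppose that $v$ is concave and $\Lambda$-Lipschitz on $B_3(y)$. Then $-\Delta v$ is a positive measure, and $D^2v$ has mass at most $C\Lambda$ in $B_2(y)$. For $|z|\le1$ it follows that $0\le\de_zv\le2\Lambda|z|$ on $B_1(y)$ and $\int_{B_1(y)}\de_zv\le C\Lambda|z|^2$. By interpolation and Minkowski's inequality,
\begin{equation}\label{Ibound}
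\|I[v]\|_{L^q(B_1(y))}\le C_q\Lambda\qquad\text{for }1\le q<1/s .
\end{equation}

Finally, we use the parabolic version of Alexandrov's theorem \cite[Appendix~2]{Kry}. A continuous function $v(x,t)$, concave in $x$ and monotone in $t$, has at a.e.\ point a Taylor expansion of second order in $x$ and first order in $t$, with remainder $o(|\Delta x|^2+|\Delta t|)$.

\section{The fractional mean curvature flow}\label{sec:frac}

In this section $\alpha:=1+s$, and points of $\R^N$ are written $X=(x,x_N)$ with $x\in\R^n$. The flow of a convex body $E_0$ is $E(t):=\{u(\cdot,t)\le0\}$. Here $u$ is the viscosity solution of the level set equation for \eqref{frac} whose initial datum is the truncated signed distance from $E_0$ \cite{Imb,CMP15}. The flow satisfies the comparison principle. It commutes with isometries and with the scaling $E(t)\mapsto\lambda E(\lambda^{-\alpha}t)$. By \cite{CNR} the sets $E(t)$ are convex. They decrease in time, because half-spaces are stationary.

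\begin{definition}
A \emph{plate} is a convex body that is invariant under $x\mapsto-x$ and under $x_N\mapsto-x_N$. Its \emph{profile} $w(x)$ is the largest $x_N$ such that $(x,x_N)$ belongs to the body, and $w(x):=0$ if there is none.
\end{definition}

A profile is concave where it is positive, and is maximal at the origin. If $E_0$ is a plate, then so is $E(t)$ as long as it has interior points. We denote its profile by $w(\cdot,t)$.

\begin{theorem}\label{thm:frac}
Let $N\ge2$, $s\in(0,1)$ and $0<\kappa<(1-s)/2$. There exists $\ell=\ell(N,s,\kappa)$ with the following property. Let $E_0$ be a plate whose profile $w_0$ is positive on the ball of radius $\ell\,w_0(0)$ centred at the origin. Then there are $T,c>0$ such that $E(t)$ is empty for $t>T$, and for $0\le t<T$
\[
c\,(T-t)^{\frac1{1+s}}\le w(0,t)\le c^{-1}(T-t)^{\frac1{1+s}},\qquad w(x,t)>0\quad\text{for }|x|\le c\,w(0,t)^{1-\kappa}.
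\]
In particular, the ratio of the diameter to the inradius of $E(t)$ diverges as $t\nearrow T$, and $E(t)/w(0,t)$ converges locally to the slab $\{|x_N|\le1\}$.
\end{theorem}

\subsection{Barriers}
Let $X$ be a regular boundary point of a closed convex set $E$, with outer normal $\nu$. Let $\rho(X,\omega)$ be the length of the chord of $E$ issuing from $X$ in the direction $\omega$. Subtracting the supporting half-space and using polar coordinates, we get
\begin{equation}\label{chord}
H_s(X,E)=\frac2s\int_{\{\omega\in\Sn:\ \omega\cdot\nu<0\}}\rho(X,\omega)^{-s}\,d\omega .
\end{equation}
Thus the slab $\{|x_N|\le a\}$ has curvature $c_0a^{-s}$, where $c_0:=\frac{2^{1-s}}s\int_{\{\omega_N<0\}}|\omega_N|^sd\omega$. Starting from $a=1$, its half-thickness is
\[
a(t):=(1-\alpha c_0t)^{1/\alpha}.
\]

\begin{lemma}\label{lem:barrier}
Let $E_0$ be a plate with $w_0(0)=1$. Then $w(\cdot,t)\le a(t)$. Moreover, for every $\de>0$ there is $\ell_\de$, independent of $E_0$, such that if $w_0\ge b_0>0$ on $B_{\ell_\de}(y)$, then
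\[
w(y,t)^\alpha\ge b_0^\alpha-(1+\de)\alpha c_0t .
\]
\end{lemma}

\begin{proof}
The first claim follows by comparison with the slab. For the second, let $Q:=\operatorname{diag}(\e,\dots,\e,1)$ with $0<\e\le1$, and let $\mathcal E:=\{QX\cdot X\le1\}$. For $X\in\pa\mathcal E$ we have
\[
\nu=\frac{QX}{|QX|},\qquad X\cdot\nu=\frac1{|QX|},\qquad \rho(X,\omega)=\frac{2|QX\cdot\omega|}{Q\omega\cdot\omega}.
\]
By \eqref{chord},
\[
\frac{H_s(X,\mathcal E)}{X\cdot\nu}=|QX|^{1-s}\,\Theta(\e,\nu),\qquad
\Theta(\e,\nu):=\frac{2^{1-s}}s\int_{\{\omega\cdot\nu<0\}}\frac{(Q\omega\cdot\omega)^s}{|\omega\cdot\nu|^s}\,d\omega .
\]
The function $\Theta$ is continuous on $[0,1]\times\Sn$, and $\Theta(0,\pm e_N)=c_0$. Also $|QX|\le1$, and the horizontal part of $QX$ has length at most $\sqrt\e$. So, when $\e$ is small, either $\nu$ is close to $\pm e_N$ or $|QX|$ is small. Hence we may fix $\e$ such that $H_s\le(1+\de)c_0\,X\cdot\nu$ on $\pa\mathcal E$.

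Define $b(t)$ by $b(t)^\alpha=b_0^\alpha-(1+\de)\alpha c_0t$. The ellipsoids $(y,0)+b(t)\mathcal E$ then shrink at least as fast as \eqref{frac} prescribes. With $\ell_\de:=\e^{-1/2}$ they lie in $E_0$ at time zero, and therefore they remain in $E(t)$.
\end{proof}

\subsection{The equation for the profile}
Let $G(\xi):=\int_0^\xi(1+\tau^2)^{-(N+s)/2}d\tau$ and $G_\infty:=G(+\infty)$. Integrating in the vertical variable, we find that the curvature of a plate at $(x,w(x))$ equals $H_1[w](x)+H_2[w](x)$, where
\begin{align}
H_1[w](x)&:=-\int_{\R^n}\frac{G(\xi_+)+G(\xi_-)}{|z|^{n+s}}\,dz,& \xi_\pm&:=\frac{w(x\pm z)-w(x)}{|z|},\label{H1}\\
H_2[w](x)&:=\int_{\R^n}g\big(w(x)+w(x+z),z\big)\,dz,& g(\tau,z)&:=2\,\frac{G_\infty-G(\tau/|z|)}{|z|^{n+s}}.\label{H2}
\end{align}
The function $G$ is odd and $1$-Lipschitz. Hence, if $w$ is concave on $B_2(x)$,
\begin{equation}\label{Hbound}
|H_1[w](x)|\le I[w](x)+C\sup w,\qquad 0\le H_2[w](x)\le C\,w(x)^{-s}.
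\end{equation}

\begin{lemma}\label{lem:eq}
Suppose that $w>0$ on $B_\rho\times[t',t'']$. Then $w$ is continuous there, $\pa_tw$ is locally integrable in the open cylinder, and
\begin{equation}\label{eq}
\pa_tw=-\sqrt{1+|\nabla w|^2}\,\big(H_1[w]+H_2[w]\big)\qquad\text{a.e.}
\end{equation}
\end{lemma}

\begin{proof}
Let $A(t):=\{u(\cdot,t)<0\}$. For $\lambda<1$ the set $\lambda E_0$ is compactly contained in $A(0)$. By scaling and comparison, $\lambda E(t)\subset A(\lambda^\alpha t)$. If $X\in\Int E(t)$, then $A(\lambda^\alpha t)$ contains a fixed ball around $X$ for all $\lambda$ close to one. Comparison with a shrinking ball gives $X\in A(t)$. Thus $A(t)=\Int E(t)$. Since $\{u\le0\}$ is closed and $\{u<0\}$ is open, $w$ is continuous in the cylinder.

The viscosity inequalities for these two sets now say the following. If a test function $\varphi$ touches $w$ from above (respectively below) at an interior point, then at that point
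\[
\pa_t\varphi+\sqrt{1+|\nabla\varphi|^2}\,(H_1[w]+H_2[w])\le0\qquad(\text{respectively }\ge0).
\]
By the parabolic Alexandrov theorem, \eqref{eq} holds a.e., with $\pa_tw$ understood pointwise.

It remains to exclude a singular part of $\pa_tw$. The question is local, and after a dilation we may assume that $B_3(y)$ is compactly contained in $B_\rho$. On a compact subinterval of $(t',t'')$, and for a small fixed $\tau_0$, put
\[
w_\e(x,t):=\min_{|\tau|\le\tau_0}\big\{w(x,t+\tau)+\tau^2/\e\big\}.
\]
For small $\e$ this function is concave and uniformly Lipschitz in $x\in B_3(y)$, and it is nonincreasing and Lipschitz in $t$. Let $(x,t)$, with $x\in B_1(y)$, be a point where $w_\e$ has a parabolic Taylor expansion, and let $\tau$ attain the minimum. A translate of $w_\e$ touches $w$ from below at $(x,t+\tau)$. Hence $I[w(\cdot,t+\tau)](x)\le I[w_\e(\cdot,t)](x)$. The viscosity inequality and \eqref{Hbound} give
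\[
0\le-\pa_tw_\e\le C\big(1+I[w_\e]\big)\qquad\text{a.e.}
\]
By \eqref{Ibound}, $\pa_tw_\e$ is bounded in $L^q$ for some $q>1$. Since $w_\e\to w$ uniformly, $\pa_tw\in L^q_{\rm loc}$.
\end{proof}

\subsection{Improvement of flatness}

\begin{definition}
A plate is \emph{$(\de,R)$-flat} if $w(0)=1$, $w>0$ in $B_R$, and the positive measure $\gamma:=-\Delta w$ in $B_R$ satisfies
\[
\gamma(B_1(y))\le\de R^{-2}\qquad\text{whenever }B_1(y)\subset B_R .
\]
\end{definition}

\begin{proposition}\label{prop:flat}
Let $0<\kappa<(1-s)/2$. There exist $\theta\in(0,\frac12)$, $\de>0$ and $R_0>1$ with the following property. Define $t_*$ by $a(t_*)=\theta$, and let $E_0$ be $(\de,R)$-flat with $R\ge R_0$. Then
\[
\tfrac12a(t)\le w(x,t)\le a(t)\qquad\text{for }|x|\le R/8,\quad 0\le t\le t_*,
\]
and, with $\vartheta:=w(0,t_*)$, the plate $\vartheta^{-1}E(t_*)$ is $(\de,\vartheta^{-\kappa}R)$-flat.
\end{proposition}

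\begin{proof}
Constants $C,c$ depend only on $N$ and $s$, while $C_\theta$ may also depend on $\theta$. We choose $\theta$ at the end, from the former constants only. Then $\de$ is taken small in terms of $\theta$, and $R_0$ large in terms of $\theta$ and $\de$.

\smallskip
\noindent\textbf{Step 1: a Lipschitz bound.}
The mean of $1-w_0$ over $\pa B_\rho$ is a convex function of $\rho$ that vanishes at $\rho=0$. Its left derivative is $\gamma(B_\rho)/\H^{n-1}(\pa B_\rho)$, so the mean is at most $C\rho^{2-n}\gamma(B_\rho)$. For $\rho=R/2$ this is at most $C\de$. Since $1-w_0$ is nonnegative and subharmonic, $w_0\ge1-C\de$ on $B_{R/4}$.

If $R\ge8\ell_\de$, Lemma~\ref{lem:barrier} gives $w^\alpha\ge a^\alpha-C\de$ for $|x|\le R/8$. Therefore
\begin{equation}\label{close}
a(t)-C_\theta\de\le w(x,t)\le a(t)\qquad\text{for }|x|\le R/8,\quad 0\le t\le t_* .
\end{equation}
For small $\de$ this proves the first claim. By concavity,
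\begin{equation}\label{lip}
|\nabla w|\le\Lambda:=C_\theta\,\de/R\le1\qquad\text{in }B_{R/16}\times[0,t_*].
\end{equation}

\smallskip
\noindent\textbf{Step 2: linearisation.}
Let $\varrho:=R/64$ and fix $x_0$ with $|x_0|\le\varrho$. We translate coordinates so that $x_0=0$, and set $b(t):=w(x_0,t)$. Then \eqref{close} and \eqref{lip} hold in $B_{3\varrho}$, and $0\le w\le1$ everywhere. Define
\[
\mathcal Av:=\int_{\R^n}\frac{\de_zv}{|z|^{n+\alpha}}\,dz,\qquad J_t(z):=\frac2{(|z|^2+4b(t)^2)^{\frac{n+\alpha}2}},\qquad j_t:=\int_{\R^n}J_t\,dz,
\]
and
\[
L_tv:=-\mathcal Av+J_t*v+j_tv .
\]
Note that $J_t=-\pa_\tau g(2b(t),\cdot)$. Differentiating the identity $\int g(2b,z)\,dz=c_0b^{-s}$ in $b$, we get
\begin{equation}\label{jt}
2j_t=s\,c_0\,b(t)^{-\alpha}.
\end{equation}
We claim that, a.e.\ in $B_\varrho\times(0,t_*)$,
\begin{equation}\label{lin}
\pa_tw=L_tw+\beta(t)+\mathcal N,\qquad|\mathcal N|\le C_\theta\Big(\Lambda^2\big(1+|x|^2+I[w]\big)+R^{-3-s}\Big),
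\end{equation}
where $\beta(t):=-c_0b^{-s}-2j_tb$ does not depend on $x$. There are three errors to estimate.

The first comes from the square root in \eqref{eq}. By \eqref{Hbound}, replacing it by $1$ costs at most $C_\theta\Lambda^2(1+I[w])$.

The second comes from $H_1$. Since $G$ is odd and $|G'(\xi)-1|\le C\xi^2$,
\[
|G(\xi_+)+G(\xi_-)-\xi_+-\xi_-|\le C\max\{\xi_+^2,\xi_-^2\}\,|\xi_++\xi_-| .
\]
We have $|\xi_\pm|\le\Lambda$ for $|z|\le\varrho$, and $|\xi_\pm|\le1/|z|$ for all $z$. Splitting \eqref{H1} at $|z|=1$ and $|z|=\varrho$ gives
\[
|H_1[w]-\mathcal Aw|\le C\big(\Lambda^2I[w]+\Lambda^3+\varrho^{-3-s}\big).
\]

The third comes from $H_2$. The numbers $\tau:=w(x)+w(x+z)$ and $2b$ lie in $[\theta/2,2]$. On this interval $|\pa_\tau^2g|\le C_\theta(1+|z|)^{-n-3-s}$. Moreover $|\tau-2b|\le\Lambda(2|x|+|z|)$ for $|z|\le\varrho$, and $|\tau-2b|\le2$ for all $z$. Taylor's formula in \eqref{H2} yields
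\[
\big|H_2[w]-c_0b^{-s}+J_t*(w-b)+j_t(w-b)\big|\le C_\theta\big(\Lambda^2(1+|x|^2)+\varrho^{-3-s}\big).
\]
This proves \eqref{lin}.

\smallskip
\noindent\textbf{Step 3: the adjoint equation.}
The operator $\mathcal A$ is a positive multiple of $(-\Delta)^{\alpha/2}$. Let $p_\tau(x)=\tau^{-n/\alpha}p_1(\tau^{-1/\alpha}x)$ be the kernel of $e^{-\tau\mathcal A}$. It is a smooth positive probability density, and
\[
|D^kp_1(x)|\le C_k(1+|x|)^{-n-\alpha-k}\qquad\text{for all }k\ge0 .
\]
For $k=0$ see \cite{BG}. The other cases follow from the identity $\nabla p_1^{(n)}(x)=-2\pi x\,p_1^{(n+2)}(|x|)$ between the radial kernels in dimensions $n$ and $n+2$.

Put $\Gamma_t:=\int_t^{t_*}J_\tau\,d\tau$ and
\[
\eta(\cdot,t):=\exp\Big(\int_t^{t_*}j_\tau\,d\tau\Big)\sum_{k\ge0}\frac{\Gamma_t^{*k}}{k!}*p_{t_*-t+\theta^\alpha},
\]
where $\Gamma_t^{*0}$ is the Dirac mass. Then $\eta>0$, $\pa_t\eta+L_t\eta=0$, and $\eta(\cdot,t_*)=p_{\theta^\alpha}$. We claim that
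\begin{equation}\label{decay}
|D^k\eta|+|D^k\pa_t\eta|\le C_\theta(1+|x|)^{-n-\alpha-k}\qquad\text{for }k\le4,\quad 0\le t\le t_* .
\end{equation}

To see this, let $\|f\|:=\max_{k\le4}\sup_x(1+|x|)^{n+\alpha+k}|D^kf(x)|$. Given $|x|\ge1$, take a standard cut-off $\chi$ that equals one on $B_{|x|/4}$ and is supported in $B_{|x|/2}$. Then
\[
D^k(f*f')=(\chi f)*D^kf'+D^k((1-\chi)f)*f' .
\]
At the point $x$, both terms are at most $C\|f\|\|f'\|\,|x|^{-n-\alpha-k}$. For $|x|\le1$ the corresponding bound is immediate. Hence $\|f*f'\|\le C\|f\|\|f'\|$. The norms of $J_t$, $p_\tau$ and $\pa_\tau p_\tau$ are at most $C_\theta$ for the relevant $t$ and $\tau$. Summing the series gives \eqref{decay}.

At time zero we have $\eta(\cdot,0)=A\,\pi*p_{t_*+\theta^\alpha}$, where $\pi$ is a probability measure and $A=\exp\int_0^{t_*}2j_t\,dt$. Since $\dot a/a=-c_0a^{-\alpha}$, we have $\int_0^{t_*}sc_0a^{-\alpha}dt=s\log(1/\theta)$. By \eqref{jt} and \eqref{close}, for small $\de$,
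\begin{equation}\label{mass}
A\le2\theta^{-s}.
\end{equation}
Note also that $c\le t_*+\theta^\alpha\le C$, with constants independent of $\theta$.

\smallskip
\noindent\textbf{Step 4: the curvature estimate.}
Let now $\chi$ be a cut-off that equals one on $B_{\varrho/2}$, is supported in $B_\varrho$, and satisfies $0\le\chi\le1$ and $|D^k\chi|\le C\varrho^{-k}$. Set $\zeta:=\chi\eta$ and $\gamma_t:=-\Delta w(\cdot,t)$, and consider
\[
M(t):=\int\zeta(\cdot,t)\,d\gamma_t=-\int w\,\Delta\zeta\,dx .
\]
By Lemma~\ref{lem:eq}, $M$ is continuous on $[0,t_*]$ and locally absolutely continuous in $(0,t_*)$. The term $\beta(t)$ in \eqref{lin} integrates to zero against $\Delta\zeta$. We may move $L_t$ onto the test function by \eqref{Ibound} and Fubini's theorem. Therefore
\[
M'=-\int w\,\Delta(\pa_t\zeta+L_t\zeta)\,dx-\int\mathcal N\,\Delta\zeta\,dx .
\]
We have
\[
\pa_t\zeta+L_t\zeta=-(1-\chi)\pa_t\eta-L_t\big((1-\chi)\eta\big),\qquad\|L_tf\|_{L^1}\le C_\theta\big(\|f\|_{L^1}+\|D^2f\|_{L^1}\big).
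\]
By \eqref{decay} and $0\le w\le1$, the first integral in $M'$ is at most $C_\theta R^{-3-s}$ in absolute value. Next, $|\Delta\zeta|\le C_\theta(1+|x|)^{-n-3-s}$. By \eqref{lin} and \eqref{Ibound}, the second integral is at most $C_\theta(\Lambda^2+R^{-3-s})$ in absolute value. Thus
\[
M(t_*)\le M(0)+C_\theta\big(\de^2R^{-2}+R^{-3-s}\big).
\]

The restriction of $\gamma_0$ to $B_\varrho$ gives mass at most $\de R^{-2}$ to every unit ball. Also $p_{t_*+\theta^\alpha}\le C(1+|x|)^{-n-\alpha}$. By \eqref{mass}, $M(0)\le C\theta^{-s}\de R^{-2}$. On the other hand, $\gamma_{t_*}\ge0$ on the support of $\chi$, and $p_{\theta^\alpha}\ge c\,\theta^{-n}$ on $B_\theta$. For $\de$ small and $R_0$ large we obtain, in the original coordinates,
\begin{equation}\label{curv}
\gamma_{t_*}(B_\theta(x_0))\le C\,\theta^{n-s}\,\de R^{-2}\qquad\text{for all }|x_0|\le R/64 .
\end{equation}

\smallskip
\noindent\textbf{Step 5: rescaling.}
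We have $\theta/2\le\vartheta\le\theta$. The profile of $\vartheta^{-1}E(t_*)$ is $\tilde w(y)=\vartheta^{-1}w(\vartheta y,t_*)$. By \eqref{curv}, for $|y|\le R/(64\vartheta)$,
\[
(-\Delta\tilde w)(B_1(y))=\vartheta^{1-n}\gamma_{t_*}(B_\vartheta(\vartheta y))\le C_*\,\theta^{1-s}\,\de R^{-2},
\]
where $C_*$ depends only on $N$ and $s$. Since $2\kappa<1-s$, we can fix $\theta$ so small that
\[
C_*\theta^{1-s}\le(\theta/2)^{2\kappa}\qquad\text{and}\qquad\theta^{1-\kappa}\le1/64 .
\]
Then $\vartheta^{-1}E(t_*)$ is $(\de,\vartheta^{-\kappa}R)$-flat.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
By scaling we may assume $w_0(0)=1$. Concavity gives $1-|x|/\ell\le w_0\le1$ in $B_\ell$. Hence, for large $\ell$, the profile $w_0$ is $(C/\ell)$-Lipschitz on $B_{R_0+3}$, and $(-\Delta w_0)(B_1(y))\le C/\ell$ for $|y|\le R_0$. So $E_0$ is $(\de,R_0)$-flat if $\ell$ is large enough.

Put $t_0:=0$, $b_k:=w(0,t_k)$ and $t_{k+1}:=t_k+b_k^\alpha t_*$. We apply Proposition~\ref{prop:flat} inductively to the flows $b_k^{-1}E(t_k+b_k^\alpha t)$. It shows that $b_k^{-1}E(t_k)$ is $(\de,b_k^{-\kappa}R_0)$-flat, that $\theta b_k/2\le b_{k+1}\le\theta b_k$, and that
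\[
\tfrac12\theta\,b_k\le w(x,t)\le b_k\qquad\text{for }|x|\le\tfrac18R_0\,b_k^{1-\kappa},\quad t_k\le t\le t_{k+1}.
\]
The times $t_k$ increase to a finite $T$, and $t_*b_{k+1}^\alpha\le T-t\le2t_*b_k^\alpha$ on $[t_k,t_{k+1}]$. This gives the stated bounds.

By comparison with a slab, $E(t)$ is empty for $t>t_k+b_k^\alpha/(\alpha c_0)$, for every $k$. Hence it is empty for $t>T$. Finally, the profile of $E(t)/w(0,t)$ has maximum $1$ at the origin, and is concave and positive on a ball whose radius tends to infinity. It therefore converges to $1$ locally uniformly.
\end{proof}

\section{The Minkowski flow of thin convex bodies}\label{sec:mink}

From now on $\phi$ and $\psi$ are arbitrary norms and $r>0$ is fixed. The Wulff shapes $W$ and $W^\psi$ are the symmetric convex bodies with support functions $\phi$ and $\psi$. We write $W_r:=rW$, and the oscillation in \eqref{per} is the essential one. We call a convex body \emph{thin} if it contains no translate of $W_r$.

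The signed distance from a convex body $K$, for the norm with unit ball $W^\psi$, is the convex Lipschitz function
\[
d_K(x)=\max_{\nu\in\Sn}\frac{x\cdot\nu-\sigma_K(\nu)}{\psi(\nu)} .
\]

\subsection{Minimising movements}
Given a thin convex body $K^0$ and a time step $h>0$, we let $K^{k+1}$ minimise
\begin{equation}\label{atw}
\Per(F)+\frac1h\int_Fd_{K^k}\,dx
\end{equation}
among bounded measurable sets. As soon as the empty set is a minimiser, we stop the scheme and take all later sets to be empty. This is the scheme of Almgren, Taylor and Wang \cite{ATW}, as used in \cite{ACM}. There a minimiser is selected through an auxiliary convex problem. The next proposition shows that no selection is needed here.

\begin{proposition}\label{prop:step}
Let $K^k$ be a thin convex body and let $\lambda:=h/(2r)$. If the empty set does not minimise \eqref{atw}, then the minimiser is unique up to null sets, and it is a convex body $K$ with $K+\lambda W^\psi\subset K^k$. Moreover,
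\begin{equation}\label{EL}
\int_{\pa K}|d_{K^k}|\,f(\nu_K)\,d\H^n=\lambda\int_{\Sn}f\,dS_{K+W_r}\qquad\text{for all }f\in C(\Sn).
\end{equation}
\end{proposition}

\begin{proof}
Write $g:=d_{K^k}$. For bounded $F$ we have $2r\,\Per(F)=\mathcal M^+(F)-\mathcal M^-(F)$, where
\[
\mathcal M^+(F):=\big|\{c:\ |W_r(c)\cap F|>0\}\big|,\qquad\mathcal M^-(F):=\big|\{c:\ |W_r(c)\setminus F|=0\}\big| .
\]

\smallskip
\noindent\textbf{Step 1: reduction to $\mathcal M^+$.}
Let $\Pi$ be a closed half-space with outer normal $e$, and let $v\in W_r$ maximise $e\cdot v$. If $x\notin\Pi$ is a density point of $F$, then $W_r(x+v)$ misses $\Pi$ and meets $F$ in positive measure. Hence
\[
\mathcal M^+(F)-\mathcal M^+(F\cap\Pi)\ge|F\setminus\Pi| .
\]
If $W_r(c)$ is essentially contained in $F$ but is not contained in $\Pi$, then $c+v\notin\Pi$ and $F$ has positive lower density at $c+v$. Hence
\[
\mathcal M^-(F)-\mathcal M^-(F\cap\Pi)\le|F\setminus\Pi| .
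\]
So intersecting with a half-space does not increase $\Per$. By lower semicontinuity, neither does intersecting with $K^k$.

Since $g>0$ outside $K^k$, it suffices to minimise \eqref{atw} among subsets of $K^k$. As $K^k$ is thin, $\mathcal M^-$ vanishes on these sets, and \eqref{atw} equals $h^{-1}\mathcal F(F)$, where
\[
\mathcal F(F):=\lambda\mathcal M^+(F)+\int_Fg\,dx .
\]

\smallskip
\noindent\textbf{Step 2: an entropic problem.}
For $\e>0$ define
\[
Au(c):=-\e\log\frac1{|W_r|}\int_{W_r(c)}e^{-u/\e}dx,\qquad Bv(x):=\e\log\frac1{|W_r|}\int_{W_r(x)}e^{v/\e}dc .
\]
Both operators are monotone and commute with translations and with the addition of constants. Hence they preserve Lipschitz bounds. Both preserve convexity, $A$ by Pr\'ekopa's theorem \cite{Pre} and $B$ by H\"older's inequality. Since $W$ is symmetric, $BA$ fixes affine functions. Let $L$ be the Lipschitz constant of $g$. If $u$ is convex and $L$-Lipschitz, it follows that
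\[
u\le BAu\le u+C_1,\qquad C_1:=L\diam W_r .
\]

Let $\varphi:\R\to(0,\infty)$ be the inverse of $y\mapsto y+\e\log(y/\lambda)$. It is convex, $0<\varphi'<1$, and $\varphi(\lambda)=\lambda$. The function $(a,b)\mapsto a+\varphi(b-a)$ is therefore convex and increasing in both variables. It also commutes with adding the same constant to $a$ and $b$. So the operator
\[
\mathcal Tu:=g+\varphi(BAu-g)
\]
is monotone and preserves the class of convex $L$-Lipschitz functions. Within this class it preserves the bounds $\lambda\le u-g\le\lambda e^{C_1/\e}$. The iterates of $g+\lambda$ thus increase to a convex $L$-Lipschitz fixed point $u_\e\ge g+\lambda$. The fixed point equation reads
\begin{equation}\label{sink}
u_\e(x)-g(x)=\lambda\,e^{(BAu_\e-u_\e)(x)/\e}=\lambda\int_{\R^N}z^\e_c(x)\,dc,
\end{equation}
where $z_c^\e$ is the probability density on $W_r(c)$ proportional to $e^{-u_\e/\e}$.

\smallskip
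\noindent\textbf{Step 3: convexity of the minimiser.}
Integrating \eqref{sink} over a bounded set $F$ gives
\begin{equation}\label{calib}
\int_F(u_\e-g)\,dx\le\lambda\mathcal M^+(F).
\end{equation}
Together with the Lipschitz bound, this shows that $u_\e-g$ is bounded uniformly in $\e$. Along a subsequence, $u_\e$ converges locally uniformly to a convex function $u\ge g+\lambda$. By \eqref{calib}, $\mathcal F(F)\ge\int_Fu$ for every bounded $F$.

If $U:=\{u<0\}$ is empty, then the empty set is a minimiser. Otherwise, let $c$ be such that $W_r(c)$ meets $U$. Then $\min_{W_r(c)}u<0$, and hence $\int_Uz_c^\e\,dx\to1$. By \eqref{sink} and Fatou's lemma, $\int_U(u-g)\ge\lambda\mathcal M^+(U)$. Therefore $\mathcal F(U)=\int_Uu$.

It follows that $K:=\overline U=\{u\le0\}$ is the unique minimiser of $\mathcal F$. Since $u\ge g+\lambda$, we have $K\subset\{g\le-\lambda\}$, that is, $K+\lambda W^\psi\subset K^k$. By Step~1, $K$ is also the unique minimiser of \eqref{atw}.

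\smallskip
\noindent\textbf{Step 4: the Euler--Lagrange equation.}
In the notation of \eqref{alex}, $K_\tau+W_r\subset(K+W_r)_\tau$. Hence the function
\[
\tau\mapsto\lambda|(K+W_r)_\tau|+\int_{K_\tau}g\,dx
\]
is at least $\mathcal F(K_\tau)$, and so has a minimum at $\tau=0$. Formula \eqref{alex} gives \eqref{EL}.
\end{proof}

\subsection{Convergence of the scheme}
Set $K_h(t):=K^{[t/h]}$, where $[\cdot]$ is the integer part.

\begin{definition}
A \emph{variational flow} starting from $K^0$ is a family $K(t)$ such that, along some sequence $h\to0$, $K_h(t)\to K(t)$ in $L^1$ for every $t\ge0$. Its \emph{extinction time} is $T:=\inf\{t:\ |K(t)|=0\}$.
\end{definition}

When $\psi$ is $\phi$-regular in the sense of \cite{ACM}, these are, for $t<T$, the variational superflows constructed there. We do not need this assumption. We put
\[
m:=\frac{r^{N-2}}2\int_{\Sn}\psi\,dS_W,\qquad\mu:=\frac{\psi\,S_W}{\int\psi\,dS_W},
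\]
so that $\mu$ is a probability measure and $\frac1{2r}\psi S_{W_r}=m\mu$.

\begin{proposition}\label{prop:limit}
Variational flows starting from a thin convex body exist. For each of them $0<T<\infty$, the set $K(t)$ is a convex body for $t<T$, and
\begin{equation}\label{strict}
K(t')+\tfrac{t'-t}{2r}W^\psi\subset K(t)\qquad\text{for }t<t'<T,
\end{equation}
\begin{equation}\label{vol}
m(T-t)\le|K(t)|\le m\big(1+C\diam K(t)\big)(T-t)\qquad\text{for }t<T .
\end{equation}
Moreover, let $D(\nu,t):=\liminf_{\tau\searrow0}\tau^{-1}\big(\sigma_{K(t-\tau)}(\nu)-\sigma_{K(t)}(\nu)\big)$. Then, for a.e.\ $t\in(0,T)$,
\begin{equation}\label{speed}
D(\cdot,t)\,S_{K(t)}\ge m\mu\qquad\text{as measures on }\Sn .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: compactness.}
Comparing $K^{k+1}$ with $K^k$ in \eqref{atw} and summing, we get
\begin{equation}\label{diss}
\sum_k\frac1h\int_{K^k\setminus K^{k+1}}|d_{K^k}|\,dx\le\Per(K^0).
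\end{equation}
By convexity $|\{-\tau\le d_{K^k}\le0\}|\le C\tau$. So the volume lost in $j$ consecutive steps is at most $Cj\tau+Ch/\tau$ for every $\tau>0$, and hence at most $C\sqrt{jh}$. Thus variational flows exist and are continuous in $L^1$, and the convergence is locally uniform in time. In particular $T>0$.

For $t<T$ the limit is a convex body. On compact subintervals of $[0,T)$ the convergence is uniform in the Hausdorff distance. Proposition~\ref{prop:step} gives \eqref{strict}, and therefore $T<\infty$.

\smallskip
\noindent\textbf{Step 2: the velocity.}
Fix $t_1<T$ and place the origin in $\Int K(t_1)$. For $t\le t_1$, let $\rho_h(\omega,t)$ and $\rho(\omega,t)$ be the radial functions of $K_h(t)$ and $K(t)$. Put
\[
v_h(\omega,t):=\frac{\rho_h(\omega,t-h)-\rho_h(\omega,t)}h>0\qquad\text{for }t\ge h .
\]
For small $h$, all these bodies contain a fixed ball centred at the origin. So $|d_{K^k}(\tau\omega)|\ge c(\rho_{K^k}(\omega)-\tau)$ for $0\le\tau\le\rho_{K^k}(\omega)$. By \eqref{diss}, $v_h$ is bounded in $L^2(\Sn\times(h,t_1))$, and it converges weakly to $-\pa_t\rho$.

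Let $x:=\rho_h(\omega,t)\omega$ and $K':=K_h(t-h)$. Let $\nu'$ be a normal to $K'$ at $\rho_{K'}(\omega)\omega$. Let $\nu''$ attain the maximum in the definition of $d_{K'}(x)$; it is a normal to $K'$ at a boundary point nearest to $x$. Then
\[
\frac{\omega\cdot\nu''}{\psi(\nu'')}\le\frac{|d_{K'}(x)|}{h\,v_h(\omega,t)}\le\frac{\omega\cdot\nu'}{\psi(\nu')} .
\]
For a.e.\ $(\omega,t)$ the normal $\nu$ to $K(t)$ at $\rho\omega$ is unique. At such points $\nu'$, $\nu''$ and $\nu_{K_h(t)}(x)$ all converge to $\nu$. The middle ratio is therefore bounded and converges a.e.\ to $\omega\cdot\nu/\psi(\nu)$.

We apply \eqref{EL} to $f\psi$, write the left-hand side in radial coordinates, divide by $h$ and integrate over time intervals. In the limit we find that, for a.e.\ $t<t_1$ and all $f\in C(\Sn)$,
\begin{equation}\label{weak}
\int_{\pa K(t)}f(\nu)\,v\,d\H^n=\frac1{2r}\int_{\Sn}f\psi\,dS_{K(t)+W_r},\qquad v:=-(\omega\cdot\nu)\,\pa_t\rho .
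\end{equation}

\smallskip
\noindent\textbf{Step 3: conclusion.}
The choice $f=1$ gives $-\frac d{dt}|K(t)|=\frac1{2r}\int\psi\,dS_{K(t)+W_r}$. The body $K(t)+W_r$ contains a translate of $W_r$ and lies in a translate of $(r+C\diam K(t))W$. Integrating from $t$ to $T$ gives \eqref{vol}.

Next, $\sigma_{K(t-\tau)}(\nu)\ge\rho(\omega,t-\tau)\,\omega\cdot\nu$. Equality holds at $\tau=0$ when $\nu$ is the normal at $\rho(\omega,t)\omega$. Hence $D(\nu,t)\ge v$ at a.e.\ point of $\pa K(t)$, for a.e.\ $t$. Now \eqref{speed} follows from \eqref{weak} and $S_{K(t)+W_r}\ge S_{W_r}$.
\end{proof}

\section{Asymptotic behaviour of the Minkowski flow as $t\to T^-$}\label{sec:asym}

Following \cite{BLYZ}, we say that $\mu$ satisfies the \emph{strict subspace concentration condition} if
\begin{equation}\label{SC}
\mu(\xi\cap\Sn)<\frac{\dim\xi}N\qquad\text{for every linear subspace $\xi$ with }0<\dim\xi<N .
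\end{equation}

\begin{theorem}\label{thm:mink}
Let $\phi,\psi$ be norms on $\R^N$, and let $K(t)$ be a variational flow starting from a thin convex body. Then the following holds.
\begin{itemize}
\item[(i)] As $t\nearrow T$, the bodies $K(t)$ converge to a point $x_0$, and $|K(t)|=(m+o(1))(T-t)$.
\item[(ii)] If \eqref{SC} holds, then the rescaled bodies
\[
\widetilde K(t):=\big(m(T-t)\big)^{-1/N}\big(K(t)-x_0\big)
\]
are uniformly bounded. Each of their limit points as $t\nearrow T$ is a convex body $L\ni0$ of volume one that satisfies $\frac1N\sigma_LS_L=\mu$.
\item[(iii)] If $\phi$ and $\psi$ are the Euclidean norm, then $\widetilde K(t)$ converges in the Hausdorff distance to the ball of volume one centred at the origin.
\end{itemize}
\end{theorem}

\begin{remark}
If $\phi$ is of class $C^2$ away from the origin, then $S_W$ is absolutely continuous and \eqref{SC} holds for every $\psi$. If $\psi=\phi$, then $\mu$ is the normalised cone-volume measure of $W$. By \cite{BLYZ}, \eqref{SC} then holds unless $W$ is the sum of two convex sets lying in complementary proper subspaces. So (ii) covers all other crystalline anisotropies with their natural mobility.
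\end{remark}

For $t<T$ and $z\in\Int K(t)$ we write $\sigma_z(\cdot,t):=\sigma_{K(t)-z}$ and
\[
\mathcal V_z(t):=\frac{\sigma_z(\cdot,t)\,S_{K(t)}}{N|K(t)|},\qquad\mathcal E_z(t):=\int_{\Sn}\log\sigma_z(\cdot,t)\,d\mu,\qquad\mathcal E^*(t):=\sup_{z\in\Int K(t)}\mathcal E_z(t).
\]
Thus $\mathcal V_z(t)$ is a probability measure. We denote by $\|\cdot\|$ the total variation norm.

\begin{lemma}\label{lem:entropy}
Let $t_1<t_2<T$ and $z\in\Int K(t_2)$. For every Borel set $\Omega\subset\Sn$,
\begin{equation}\label{ent1}
\int_\Omega\log\frac{\sigma_z(\cdot,t_1)}{\sigma_z(\cdot,t_2)}\,d\mu\ge\frac{m\,\mu(\Omega)^2}N\int_{t_1}^{t_2}\frac{dt}{|K(t)|}.
\end{equation}
Moreover,
\begin{equation}\label{ent2}
\mathcal E_z(t_1)-\mathcal E_z(t_2)\ge\frac mN\int_{t_1}^{t_2}\frac{1+\frac14\|\mathcal V_z(t)-\mu\|^2}{|K(t)|}\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Let $f$ be the density, with respect to $\mu$, of the absolutely continuous part of $\mathcal V_z(t)$. Then $\int f\,d\mu\le1$. By \eqref{speed}, for a.e.\ $t$ we have $f>0$ and
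\[
\frac D{\sigma_z}\ge\frac m{N|K(t)|}\,\frac1f\qquad\mu\text{-a.e.}
\]
For each $\nu$ the function $t\mapsto\log\sigma_z(\nu,t)$ is nonincreasing. So its decrease over $[t_1,t_2]$ is at least $\int_{t_1}^{t_2}D/\sigma_z\,dt$. By the Cauchy--Schwarz inequality $\int_\Omega f^{-1}d\mu\ge\mu(\Omega)^2$, which gives \eqref{ent1}.

The singular part of $\mathcal V_z(t)$ has mass $\int(1-f)\,d\mu$. Hence $\|\mathcal V_z(t)-\mu\|\le2\int|1-f|\,d\mu$. Using Cauchy--Schwarz again,
\[
\int\frac{d\mu}f=\int\frac{(1-f)^2}f\,d\mu+2-\int f\,d\mu\ge1+\Big(\int|1-f|\,d\mu\Big)^2\ge1+\tfrac14\|\mathcal V_z(t)-\mu\|^2 .
\]
This gives \eqref{ent2}.
\end{proof}

The next lemma is a quantitative form of the compactness argument in \cite{BLYZ}.

\begin{lemma}\label{lem:coer}
If \eqref{SC} holds, there are $\beta\in(0,1)$ and $C$ such that
\[
\mathcal E^*(t)\ge\beta\log\diam K(t)+\frac{1-\beta}N\log|K(t)|-C\qquad\text{for all }t<T .
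\]
\end{lemma}

\begin{proof}
By compactness of the Grassmannians, there are $\tau,\beta\in(0,1)$ such that
\[
\mu\big(\{\nu:\ \dist(\nu,\xi)\le\tau\}\big)\le(1-\beta)\frac kN
\]
for every subspace $\xi$ of dimension $k\in\{1,\dots,N-1\}$. Let $z$ be the centre of the John ellipsoid of $K(t)$. Let $a_1\le\dots\le a_N$ be its semi-axes, and let $\xi_k$ be the span of the first $k$ axes. For $\nu\in\Sn$, let $j(\nu)$ be the least $k\ge1$ with $\dist(\nu,\xi_k)\le\tau$. Then $\sigma_z(\nu,t)\ge\tau a_{j(\nu)}$, and
\begin{align*}
\int\log a_{j(\nu)}\,d\mu&=\log a_N-\sum_{k<N}\mu(\{j\le k\})\log\frac{a_{k+1}}{a_k}\\
&\ge\log a_N-(1-\beta)\sum_{k<N}\frac kN\log\frac{a_{k+1}}{a_k}=\beta\log a_N+\frac{1-\beta}N\sum_{k=1}^N\log a_k .
\end{align*}
By John's theorem, $a_N$ is comparable with $\diam K(t)$ and $\prod_ka_k$ with $|K(t)|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mink}]
\textbf{Step 1: extinction at a point.}
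The set $Z:=\bigcap_{t<T}K(t)$ is nonempty, compact and convex. By \eqref{strict} it lies in the interior of each $K(t)$. Suppose that $Z$ contains a segment $[z-e,z+e]$ with $e\ne0$. The measure $S_W$ is not concentrated on a hyperplane, so $\Omega:=\{\nu:\ |\nu\cdot e|\ge c\}$ has positive $\mu$-measure for some $c>0$. On $\Omega$ we have $\sigma_z\ge c$. Hence the left-hand side of \eqref{ent1} stays bounded as $t_2\nearrow T$, while the right-hand side diverges by \eqref{vol}. This contradiction shows that $Z=\{x_0\}$. Together with \eqref{vol}, it proves (i).

\smallskip
\noindent\textbf{Step 2: a rate for the diameter.}
Assume \eqref{SC}, and fix $\e>0$ with $(1+\e)^{-1}>1-\beta$. By (i), $|K(t)|\le(1+\e)m(T-t)$ for $t$ close to $T$. Taking the supremum over $z$ in \eqref{ent2}, we get
\[
\mathcal E^*(t)\le C+\frac{\log(T-t)}{N(1+\e)} .
\]
Lemma~\ref{lem:coer} and the lower bound in \eqref{vol} then give $\diam K(t)\le C(T-t)^\gamma$ for some $\gamma>0$. By the upper bound in \eqref{vol},
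\[
\frac m{|K(t)|}\ge\frac1{T-t}-C(T-t)^{\gamma-1}.
\]

\smallskip
\noindent\textbf{Step 3: the limit shapes.}
Let $\mathcal G_z$ and $\mathcal G^*$ be obtained from $\mathcal E_z$ and $\mathcal E^*$ by subtracting $\frac1N\log(m(T-t))$. By \eqref{ent2} and Step~2, for $t_1<t_2<T$ and $z\in\Int K(t_2)$,
\begin{equation}\label{almost}
\mathcal G_z(t_2)+c\int_{t_1}^{t_2}\frac{\|\mathcal V_z(t)-\mu\|^2}{T-t}\,dt\le\mathcal G_z(t_1)+C(T-t_1)^\gamma .
\end{equation}
In particular, $\mathcal G^*(t_2)\le\mathcal G^*(t_1)+C(T-t_1)^\gamma$. By Lemma~\ref{lem:coer},
\[
\mathcal G^*(t)\ge\beta\log\diam\widetilde K(t)-C\ge-C' .
\]
It follows that $\mathcal G^*$ has a finite limit $\mathcal G_\infty$, and that the bodies $\widetilde K(t)$ are uniformly bounded.

In \eqref{almost}, choose $z$ almost optimal for $\mathcal G^*(t_2)$ and let $t_2\nearrow T$. Then $z\to x_0$, and we obtain $\mathcal G_\infty\le\mathcal G_{x_0}(t_1)+C(T-t_1)^\gamma$. Hence $\mathcal G_{x_0}(t)\to\mathcal G_\infty$ as well. Now \eqref{almost} with $z=x_0$ gives
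\[
\int_0^T\frac{\|\mathcal V_{x_0}(t)-\mu\|^2}{T-t}\,dt<\infty .
\]

Let $t_j\nearrow T$ and $\widetilde K(t_j)\to L$. Then $L$ is a convex body with $0\in L$ and $|L|=1$. By the integral bound, there are $t_j'\ge t_j$ with $(T-t_j')/(T-t_j)\to1$ and $\mathcal V_{x_0}(t_j')\to\mu$. Since $K(t_j')\subset K(t_j)$ and the ratio of their volumes tends to one, $\widetilde K(t_j')\to L$ too. The measure $\mathcal V_{x_0}$ is invariant under dilations about $x_0$, and surface area measures are weakly continuous. Therefore $\frac1N\sigma_LS_L=\mu$, which proves (ii).

\smallskip
\noindent\textbf{Step 4: the isotropic case.}
Now $\mu$ is the uniform measure, so \eqref{SC} holds. Let $L$ be a limit point. We first show that $0\in\Int L$, by the reflection argument of \cite{GN}. Since $\mathcal G^*$ and $\mathcal G_{x_0}$ have the same limit, Fatou's lemma gives
\begin{equation}\label{maxent}
\int\log\sigma_{L-z}\,d\mu\le\mathcal G_\infty\le\int\log\sigma_L\,d\mu\qquad\text{for all }z\in\Int L .
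\end{equation}
The equation in (ii) shows that $\sigma_L>0$ a.e.\ and that $1/\sigma_L\in L^1(\mu)$.

Suppose that $0\in\pa L$. The interior of the tangent cone at $0$ meets its dual cone. Indeed, a nonzero vector separating the two would belong to the dual cone and have nonpositive scalar product with itself. So there is an outer unit normal $e$ at $0$ with $-\tau e\in\Int L$ for small $\tau>0$.

For $\nu\cdot e>0$, let $\nu^*$ be the reflection of $\nu$ across $e^\perp$. Since $L\subset\{x\cdot e\le0\}$, we have $\sigma_L(\nu)\le\sigma_L(\nu^*)$. The inequality is strict near $\nu=e$. Hence the concave function $\tau\mapsto\int\log(\sigma_L+\tau\,e\cdot\nu)\,d\mu$ has right derivative
\[
\int\frac{e\cdot\nu}{\sigma_L(\nu)}\,d\mu>0
\]
at $\tau=0$. This contradicts \eqref{maxent}, so $0\in\Int L$.

Thus $S_L$ has a positive Lipschitz density, proportional to $1/\sigma_L$. By the regularity theory for the Minkowski problem \cite{Caf} and Schauder estimates, $\pa L$ is smooth and has positive curvature. Its Gauss curvature is a constant multiple of $x\cdot\nu$. A smooth closed strictly convex hypersurface with this property is a sphere centred at the origin. This is \cite{AL} for $N=2$ and \cite{BCD} for $N\ge3$; see also \cite{And99} for $N=3$. So the only limit point of $\widetilde K(t)$ is the centred ball of volume one, and (iii) follows.
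\end{proof}

\end{document}
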